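\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\nil}{{\mathfrak n}}
\newcommand{\cale}{{\mathcal E}}
\newcommand{\ch}{{\mathrm{ch}}}
\newcommand{\tr}{{\mathrm{tr}}}

\title{Poincar\'e duality groups that are not of type $FH$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For each $n\geq 4$ we construct continuously many $n$-dimensional
Poincar\'e duality groups that admit no free cocompact action on an
acyclic complex. This answers a question of Kapovich and Kleiner. The
groups come from graphical small cancellation and an algebraic
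blow-down of a 4-manifold, and the obstruction is a Chern character.
\end{abstract}

\section{Introduction}

The fundamental group of a closed aspherical manifold satisfies
Poincar\'e duality, and Wall asked whether every Poincar\'e duality
group arises in this way. Davis showed that in each dimension
$n\geq4$ the answer is no~\cite{davpd}. He applied his reflection group
trick to the groups of Bestvina and Brady~\cite{bb} to obtain
Poincar\'e duality groups that are not finitely presented. Leary later
found uncountably many such groups~\cite{fpg}. Finitely presented
counterexamples have been given by Fowler for the analogous question
over~$\qq$~\cite{fowler}, and recently by OpenAI for the integral
question in dimension four~\cite{openai}.

In each of the integral examples, duality still has a geometric source.
The groups of Davis and Leary are deck groups of acyclic covers of
closed manifolds, and the group of~\cite{openai} has a finite
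classifying space. Thus all of them are of type $FH$: they act freely
and cocompactly on acyclic complexes. Kapovich and Kleiner asked
whether every Poincar\'e duality group has this property~\cite{kk}. It
is a very weak form of Wall's question, since the complex is not
required to be a manifold, to be simply connected, or to have the right
dimension. We show that even this form has a negative answer.

\begin{theorem}\label{thm:main}
For each $n\geq4$ there are continuously many isomorphism types of
$n$-dimensional Poincar\'e duality groups that are of type $FL$ but not
of type $FH_3(\qq)$. In particular, none of these groups acts freely
and cocompactly on an acyclic CW-complex.
\end{theorem}

\begin{corollary}\label{cor:main}
None of these groups is the quotient of a finitely presented group by a
normal subgroup $N$ with $H_1(N;\qq)=H_2(N;\qq)=0$.
\end{corollary}

The subscript~3 cannot be lowered, because every group of type $FP_2$
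is of type $FH_2$.

Our starting point is an idea of Brown and Leary~\cite{bl}. They use
subdivided copies of the 1-skeleton of a finite acyclic complex as
graphical relators, which gives surjections with acyclic kernels, and
they use stable letters to deduce infinitely many polygon relations from
finitely many. We replace their acyclic complex by a punctured surface,
and add stable letters that join the copies at different scales into an
infinite grope. (For gropes see~\cite{fq}.) The kernel is then acyclic
only in the limit. To state the outcome, let
\[\omega(y_1,y_2,y_3,y_4)=y_4y_2y_1^{-1}y_2^{-1}y_3^{-1}y_4^{-1}y_3y_1,\]
a word in which each letter has exponent sum zero.

\begin{theorem}\label{thm:grope}
There are a finite connected $2$-complex $Z$, elements $x_j$ and $g_{jk}$
of $\pi_1(Z)$ for $j\geq0$ and $1\leq k\leq4$, and a homomorphism
$\eta:\pi_1(Z)\to\zz^4$, with the following properties.
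\begin{enumerate}
\item For each $j$, $x_j=\omega(u_{j1},\ldots,u_{j4})$, where
$u_{jk}=g_{jk}x_{j+1}g_{jk}^{-1}$.
\item For each $j$, $\eta(x_j)=0$ and
$\eta(g_{j1}),\ldots,\eta(g_{j4})$ are distinct.
\item For each $m\geq1$, the complex $Z(m)$ obtained by attaching a
$2$-cell to $Z$ along $x_m$ is aspherical.
\end{enumerate}
\end{theorem}

We thicken $Z$ to a 4-manifold and attach a 2-handle along $x_0$. The
core of the handle and the first stage of the grope form a closed
surface, which we arrange to have equivariant self-intersection one.
Davis's trick then gives a closed 4-manifold $M$ and surjections
\[\pi_1(M)\to E_1\to E_2\to\cdots\to E=\varinjlim E_m.\]
The reduced homology of the $E$-cover of $M$ is freely generated by
copies of this surface. They can be blown down algebraically, and so
$E$ is a Poincar\'e duality group.

If $E$ were of type $FH_3(\qq)$, the blow-down could be realized by a
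space already over some $E_m$. Such a space determines a nilpotent
extension of the group algebra $\rr E_m$, and a trace on this extension
gives a Chern character $H_4(E_m;\rr)\to\rr$. We show that this
character must vanish. On the other hand, its value on the fundamental
class of $M$ is the trace of the square of an iterated commutator read
from the grope, and the trace can be chosen to make this non-zero. The
obstruction is modelled on the effect that $\pm1$ surgery along a
$d$-fold commutator has on Milnor invariants of length
$2d$~\cite{cgo,cst}, although we use no results from that theory.

Section~\ref{sec:background} collects the results that we quote.
Theorem~\ref{thm:grope} is proved in Sections~\ref{sec:smallc}
and~\ref{sec:graphgp}, and the groups $E$ are constructed in
Section~\ref{sec:blow}. Section~\ref{sec:chern}, which is independent of
the construction, concerns the Chern character. The proofs of
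Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are completed in
Section~\ref{sec:obstruction}, and Section~\ref{sec:ques} contains some
questions.

\section{Background}\label{sec:background}

A group $G$ is \emph{of type $FH_n(R)$} if there is a free
$G$-CW-complex with finitely many orbits of cells whose reduced homology
with coefficients in $R$ vanishes in degrees less than~$n$. It is
\emph{of type $FH$} if there is such a complex that is acyclic. It is
\emph{of type $FL$} (resp.~$FP$) if $\zz$ has a finite resolution by
finitely generated free (resp.\ projective) $\zz G$-modules. An
\emph{$n$-dimensional Poincar\'e duality group} is a group of type $FP$
such that $H^i(G;\zz G)$ is infinite cyclic for $i=n$ and zero
otherwise. See~\cite{bb,brobook}.

Let $\Delta$ be a graph whose edges are oriented and labelled by a
finite alphabet, in such a way that paths without backtracking have
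reduced labels. The group defined by $\Delta$ is generated by the
alphabet, with the labels of closed paths as relators. A \emph{piece} is
a reduced word that labels two distinct paths in $\Delta$. The
labelling satisfies $C'(1/6)$ if any piece that lies on a simple cycle
is shorter than one sixth of that cycle. This condition is due to
Gromov~\cite{gromov}; see also~\cite{ollivier}.

\begin{theorem}\label{thm:sc}
Suppose that $\Delta$ satisfies $C'(1/6)$ and defines the group $H$.
\begin{enumerate}
\item Choose a free basis for the fundamental group of each component of
$\Delta$. The presentation $2$-complex for $H$ whose relators are the
cyclically reduced labels of these bases is aspherical.
\item Let $w$ be a non-empty cyclically reduced word that is trivial
in~$H$. There is a simple cycle in $\Delta$ with label $uv$, where $u$
is a subword of a cyclic permutation of $w$ and $v$ is a concatenation
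of at most three pieces. In particular $|v|<|u|$.
\end{enumerate}
\end{theorem}

The first part is~\cite[Thm.~2.18]{gruber}. For the second,
\cite[Lemma~2.13]{gruber} gives a van Kampen diagram for $w$ whose faces
are labelled by simple cycles and whose interior arcs are pieces (see
also~\cite[Sec.~2]{grusis}), and Greendlinger's
lemma~\cite[Sec.~V.4]{lynsch} applies to this diagram.

We shall use the fact that a graph of aspherical complexes with
$\pi_1$-injective edge maps is aspherical~\cite[Sec.~1.B]{hatcher}.

Finally we need two results about nilpotent quotients. Write
$\gamma_nN$ for the lower central series of a group $N$, and
$\gamma_n^\qq N$ for the subgroup of elements that have a non-zero power
in $\gamma_nN$.

\begin{theorem}\label{thm:nilp}
Let $F$ be a free group.
\begin{enumerate}
\item {\rm(Stallings~\cite{sta})} If $H_2(N;\qq)=0$ and $F\to N$ induces
an isomorphism on $H_1(-;\qq)$, then for each $n$ it induces an
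isomorphism
$(\gamma_nF/\gamma_{n+1}F)\otimes\qq\to
(\gamma^\qq_nN/\gamma^\qq_{n+1}N)\otimes\qq$.
\item {\rm(Igusa--Orr~\cite{io})} The map
$H_3(F/\gamma_{2n}F;\qq)\to H_3(F/\gamma_nF;\qq)$ is zero.
\end{enumerate}
\end{theorem}

The second part passes from finite to infinite rank by taking direct
limits. In the first part, induction over central extensions shows that
$F/\gamma_nF\to N/\gamma_n^\qq N$ is an isomorphism on rational
homology.

\section{Using graphical small cancellation}\label{sec:smallc}

Take vertices $v_i$ for $i\in\zz/10$. Join $v_i$ to $v_{i+1}$ by a path
$r_i$ of 7 edges, and join $v_i$ to $v_{i+5}$ by a path $b_i$ of 28
edges, where $b_{i+5}$ is the reverse of $b_i$. The resulting graph
$\Lambda$ is a subdivided M\"obius ladder. We call the fifteen paths its
\emph{arcs}. Every cycle contains at least four arcs. We single out
seven simple cycles:
\begin{gather*}
c=r_0r_1\cdots r_9,\qquad
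y_k=r_{k-1}b_kr_{k+4}^{-1}b_{k-1}^{-1}\quad(1\leq k\leq4),\\
p=r_0b_1r_6b_7r_2b_3r_8b_9r_4b_5,\qquad
q=r_1b_2r_7b_8r_3b_4r_9b_0r_5b_6.
\end{gather*}
The cycles $c$ and $y_k$ have length 70, while $p$ and $q$ have
length~175. Each component of $p\cap q$ is an arc $b_i$. Each component
of the intersection of $c$ with one of the other six cycles is an arc
$r_i$. Each of $y_k\cap p$ and $y_k\cap q$ is a path of length~63.

Base these cycles at $v_0$ using the tree formed by $b_0$ and the arcs
$r_i$ with $i\neq4,9$. Then $\pi_1(\Lambda)$ is free on
$b_1,\ldots,b_4,r_4,r_9$, and with $b_0=1$ we have
\[y_k=b_kb_{k-1}^{-1},\quad p=b_1b_2^{-1}b_3b_4^{-1}r_4,\quad
q=b_2b_3^{-1}b_4r_9b_1^{-1},\quad c=r_4r_9.\]
Hence $p,q,y_1,\ldots,y_4$ is a free basis. Modulo $p$ and $q$ one finds
that $r_4=y_4y_2$ and
$r_9=y_1^{-1}y_2^{-1}y_3^{-1}y_4^{-1}y_3y_1$, and so
\begin{equation}\label{eq:omega}
c=\omega(y_1,y_2,y_3,y_4)\quad\hbox{modulo $p$ and $q$.}
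\end{equation}

Our alphabet is the set of edges of $\Lambda$, each with a fixed
orientation. For $j\geq0$ let $\Lambda[j]$ be obtained by subdividing
each edge $e$ into $2^j$ edges labelled $e$. For a cycle
$z=e_1\cdots e_l$, let $z[j]$ be the corresponding cycle in
$\Lambda[j]$, which has label $z^{(j)}=e_1^{2^j}\cdots e_l^{2^j}$. We
call $j$ the \emph{level}. Fix $m\geq1$, and let $H_m$ be the group
defined by
\[\Delta_m=\bigsqcup_{j<m}\Lambda[j]\ \sqcup\ c[m]\ \sqcup\
\bigsqcup_{j\geq m}\bigl(p[j]\sqcup q[j]\bigr).\]

\begin{proposition}\label{prop:sc}
The graph $\Delta_m$ satisfies $C'(1/6)$. A piece that lies in
$\Lambda[j]$, for $j<m$, meets the interiors of at most two edges
of~$\Lambda$.
\end{proposition}

\begin{proof}
A \emph{syllable} of a word is a maximal subword that is a power of one
letter. A piece with at most two syllables meets the interiors of at
most two edges of $\Lambda$. At level $j$ it therefore has length at
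most $2\cdot2^j$, whereas cycles have length at least $28\cdot2^j$.

If a piece has three or more syllables, then the length of an inner
syllable determines the level $j$, and its letter determines the
position in $\Lambda[j]$. So the two occurrences lie in different
components of the same level. Hence $j\geq m$ and the piece lies in one
arc. Its length is at most $28\cdot 2^j$ in $p[j]$ or $q[j]$, and at
most $7\cdot2^m$ in $c[m]$. Since $6\cdot28<175$ and $6\cdot7<70$, the
claim follows.
\end{proof}

For $l\geq13$ and a set $T$ of non-negative integers, put
\[C(l,T)=\langle a_1,\ldots,a_l\,:\,a_1^{2^j}\cdots a_l^{2^j},\
j\in T\rangle.\]
These are the polygon groups of~\cite{bl}. Every piece has at most two
syllables, and so the presentation satisfies $C'(1/6)$. The next
proposition is an analogue of the embedding of polygon groups proved
there.

\begin{proposition}\label{prop:inject}
Let $z=e_1\cdots e_l$ be one of the seven cycles, and let $T$ be the set
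of $j$ for which $\Delta_m$ contains $z[j]$. Then $a_i\mapsto e_i$
defines an injection $C(l,T)\to H_m$.
\end{proposition}

\begin{proof}
Suppose that $w$ is a shortest word representing a non-trivial element
of the kernel. It is cyclically reduced, so Theorem~\ref{thm:sc} gives a
simple cycle $\delta$ with label $uv$, of level $j$ say. The word $u$
involves only letters of $z$. If $\delta=z[j]$, then replacing $u$ by
$v^{-1}$ shortens $w$ without changing its conjugacy class in $C(l,T)$.
So $\delta\neq z[j]$.

If $j<m$, then $\delta$ contains an arc that is not in $z$, and this arc
lies in $v$. But an arc has at least seven edges, while three pieces
meet the interiors of at most six. If $j\geq m$, then $\delta$ is one of
$p[j]$, $q[j]$, $c[j]$, and $u$ lies in a component of
$\delta\cap z[j]$. By the list of intersections above, such a component
is less than half of $\delta$. This contradicts $|v|<|u|$.
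\end{proof}

\begin{lemma}\label{lem:square}
If $T=\{j\geq0\,:\,j+1\in T'\}$, then $\phi(a_i)=a_i^2$ defines an
injection $C(l,T)\to C(l,T')$.
\end{lemma}

\begin{proof}
Let $w$ be a shortest word representing a non-trivial element of the
kernel. The cyclic word $\phi(w)$ has a subword $u$ that is more than
half of a cyclic relator or its inverse, of some level $j\in T'$. Take
$u$ to be as short as possible, so that its first and last letters are
different. An inner syllable of $u$ is a whole syllable both of
$\phi(w)$ and of the relator. Hence $2^j$ is even and $j-1\in T$. All
syllables of both cyclic words now have even length, so we may extend
the first and last syllables of $u$ to have even length. Then
$u=\phi(u')$, where $u'$ is a subword of the cyclic word $w$ that is
more than half of the relator of level $j-1$. So $w$ can be shortened, a
contradiction.
\end{proof}

\section{Graphs of groups}\label{sec:graphgp}

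Write $c=c_1\cdots c_{70}$ and $y_k=y_{k,1}\cdots y_{k,70}$ as edge
paths. Let $Z$ be the 2-complex of the following finite presentation.
The generators are the edges of $\Lambda$, together with
$t_p,t_q,s_1,\ldots,s_4$. The relations are
\begin{gather*}
p^{(0)}=q^{(0)}=1,\qquad
t_zet_z^{-1}=e^2\quad(z\in\{p,q\},\ e\hbox{ an edge of }z),\\
s_ky_{k,i}s_k^{-1}=c_i^2\quad(1\leq k\leq4,\ 1\leq i\leq70).
\end{gather*}

\begin{proof}[Proof of Theorem~\ref{thm:grope}]
Put $x_j=c^{(j)}$, and let $\eta$ record the exponent sums of
$s_1,\ldots,s_4$. Conjugating by $t_p$ and $t_q$ shows that
$p^{(j)}=q^{(j)}=1$ in $\pi_1(Z)$ for all $j$. Also
$y_k^{(j)}=s_k^{-1}x_{j+1}s_k$. Reading~(\ref{eq:omega}) at level $j$
gives property~1, where $g_{jk}$ is a word in the edges followed by
$s_k^{-1}$. Property~2 is then clear.

For property~3, let $K$ be the 2-complex with one vertex, a 1-cell for
each edge of $\Lambda$, and the following 2-cells: $p^{(j)}$ and
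$q^{(j)}$ for all $j$; $y_k^{(j)}$ for all $k$ and all $j<m$; and
$c^{(m)}$. By Theorem~\ref{thm:sc} and Proposition~\ref{prop:sc}, $K$ is
aspherical with fundamental group $H_m$. We build a graph of spaces $K'$
with the single vertex space $K$ and with six loops.

For the loop $t_z$, the edge space is the presentation complex of
$C(175,\{0,1,2,\ldots\})$. One edge map sends the generators to the
edges of $z$, and the 2-cell of level $j$ to $z^{(j)}$. The other sends
the generators to the squares of these edges, and the 2-cell of level
$j$ to $z^{(j+1)}$.

For the loop $s_k$, the edge space is the presentation complex of
$C(70,\{0,\ldots,m-1\})$. One edge map sends $a_i$ to $y_{k,i}$, and the
2-cell of level $j$ to $y_k^{(j)}$. The other sends $a_i$ to $c_i^2$,
and the 2-cell of level $j$ to a null-homotopy of $c^{(j+1)}$ that uses
only 2-cells of level $j+1$.

The edge spaces are aspherical, and the edge maps are $\pi_1$-injective
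by Proposition~\ref{prop:inject} and Lemma~\ref{lem:square}. Hence $K'$
is aspherical. It contains $Z(m)$, and the remaining cells can be added
to $Z(m)$ in pairs, as follows. First, for $j=0,1,2,\ldots$ in turn, add
$z^{(j+1)}$ and the 3-cell of level $j$ belonging to $t_z$, for $z=p,q$.
Then, for $j=m-1,\ldots,0$ in turn, add $y_k^{(j)}$ and the 3-cell of
level $j$ belonging to $s_k$, for each $k$. At each step the new 2-cell
is a free face of the new 3-cell, the rest of whose boundary is already
present. So $Z(m)\to K'$ is a homotopy equivalence.
\end{proof}

To obtain many examples, let $B$ be any group that acts freely and
cocompactly on an acyclic 2-complex, with quotient $Z_B$. There are
continuously many isomorphism types of such $B$, for example the
2-dimensional groups $G(S)$ of~\cite{bl}. All of them are finitely
generated and torsion-free. Put
\[\Gamma_m=\pi_1(Z(m))*B,\qquad \Gamma_\infty=\varinjlim\Gamma_m.\]
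The maps $\Gamma_m\to\Gamma_{m+1}$ exist because $x_j=1$ in $\Gamma_m$
for $j\leq m$. These groups are torsion-free. The map $\eta$ is defined
on each of them, where we set $\eta(B)=0$. For $1\leq m\leq\infty$, let
$Z_m$ be the regular $\Gamma_m$-cover of $Z\vee Z_B$.

\begin{proposition}\label{prop:cover}
For every $m$, $H_2(Z_m)=0$. For finite $m$, $H_1(Z_m)$ is the free
$\zz\Gamma_m$-module on the class of $x_m$, while $H_1(Z_\infty)=0$.
\end{proposition}

\begin{proof}
Let $m$ be finite. Attaching a free orbit of 2-cells to $Z_m$ along the
lifts of $x_m$ gives a tree of contractible and acyclic 2-complexes,
which is acyclic. This proves the claims for $Z_m$. By property~1 of
Theorem~\ref{thm:grope}, the class of $x_m$ is zero in $H_1(Z_{m+1})$.
The claims for $Z_\infty$ follow by taking direct limits.
\end{proof}

\section{Blowing down}\label{sec:blow}

Let $V^0$ be a compact oriented 4-manifold, built from handles of index
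at most two, that is homotopy equivalent to $Z\vee Z_B$. The map
$\pi_1(\partial V^0)\to\pi_1(V^0)$ is onto. Attach a 2-handle along a
framed knot representing $x_0$, and call the result $V$. Let $V_m$ be
its regular $\Gamma_m$-cover, for $1\leq m\leq\infty$.

The relation $x_0=\omega(u_{01},\ldots,u_{04})$ and the core of the
handle give a map to $V$ from the presentation complex of
$\langle y_1,\ldots,y_4:\omega\rangle$, sending $y_k$ to $u_{0k}$. This
map lifts to every $V_m$. The 2-cell of the presentation complex is a
cycle, and we write $\Sigma\in H_2(V_m)$ for its image. Since $\Sigma$
passes once over one lift of the new handle,
Proposition~\ref{prop:cover} gives
\begin{equation}\label{eq:V}
H_1(V_m)=H_1(Z_m),\qquad H_2(V_m)\hbox{ is free on }\Sigma,\qquad
H_i(V_m)=0\hbox{ for }i>2.
\end{equation}

\begin{lemma}\label{lem:one}
The framed knot may be chosen so that the equivariant self-intersection
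$\lambda(\Sigma,\Sigma)\in\zz\Gamma_m$ is equal to $1$ for all $m$.
\end{lemma}

\begin{proof}
It suffices to consider $m=1$, since the other values are images of this
one. The element $\lambda(\Sigma,\Sigma)$ is fixed by
$g\mapsto g^{-1}$, and $\Gamma_1$ has no element of order two. So it is
an integer plus an integer combination of terms $g+g^{-1}$.

We use the finger moves of~\cite[Thm.~5.8]{wall}. Given $g\in\Gamma_1$,
push a short arc of the knot along a loop in $\partial V^0$ representing
$g$, and then through the knot. The track of this homotopy is an annulus
in a collar, with one double point, whose group element is $g$ and whose
sign may be prescribed. The new class $\Sigma$ is represented by
inserting this annulus between the old chain in $V^0$ and the core of
the handle. Thus $\lambda(\Sigma,\Sigma)$ changes by $\pm(g+g^{-1})$
plus an integer. Finitely many such moves make it an integer, and a
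change of framing makes this integer~1.
\end{proof}

Next we apply the reflection group trick in the form used
in~\cite{davpd}; see also~\cite[Ch.~8 and~11]{davbook}. Fix a flag
triangulation of $\partial V$, with vertex set $S$, and lift it to
$\partial V_m$. Let $W_m$ be the right-angled Coxeter group of the
lifted triangulation. The \emph{mirror} of a vertex is its closed star
in the barycentric subdivision of $\partial V_m$. Let $M_m$ be obtained
from $W_m\times V_m$ by identifying $(w,v)$ with $(ws,v)$ whenever $v$
lies in the mirror of $s$. This is a connected oriented 4-manifold on
which $W_m\rtimes\Gamma_m$ acts. Define
\[E_m=\ker\bigl(W_m\rtimes\Gamma_m\to(\zz/2)^S\bigr),\]
where the map kills $\Gamma_m$ and sends each vertex to its image
in~$S$.

Point stabilizers are conjugate to finite special subgroups of $W_m$,
and these inject into $(\zz/2)^S$. So $E_m$ acts freely. The quotient is
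a closed oriented manifold $M$ that does not depend on $m$, made from
$r=2^{|S|}$ copies of $V$. We obtain compatible surjections from
$G=\pi_1(M)$ to the groups $E_m$. The group $E=E_\infty$ is the direct
limit of the $E_m$, and it contains $B$.

Let $\iota_1,\ldots,\iota_r:V\to M$ be the inclusions of the copies
of~$V$. Join each to the base point by a path, taking $\iota_1$ to be
the copy that induces the inclusion $\Gamma_m\leq E_m$. Write
$\Sigma_i\in H_2(M_m)$ for the image of $\Sigma$ under $\iota_i$. For
finite $m$, write $\xi_i\in H_1(M_m)$ for the class of $\iota_i(x_m)$.

\begin{proposition}\label{prop:M}
For finite $m$, $H_1(M_m)$ is the free $\zz E_m$-module on
$\xi_1,\ldots,\xi_r$, while $H_1(M_\infty)=0$. For all $m$, $H_2(M_m)$
is free on $\Sigma_1,\ldots,\Sigma_r$ and the higher homology is zero.
Moreover $\lambda(\Sigma_i,\Sigma_j)=\epsilon_i\delta_{ij}$, where
$\epsilon_i=\pm1$.
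\end{proposition}

\begin{proof}
Build $M_m$ by adding the chambers $w\times V_m$ in order of the length
of $w$. Each chamber after the first is attached along a 3-disc. Hence
the reduced homology of $M_m$ is induced from that of $V_m$, from
$\Gamma_m$ to $W_m\rtimes\Gamma_m$. Now use~(\ref{eq:V}) and restrict to
$E_m$. Cycles in the interiors of different chambers are disjoint, so
the last claim follows from Lemma~\ref{lem:one}.
\end{proof}

\begin{lemma}\label{lem:eval}
Let $F$ be a free module over $\zz E_m$ or $\rr E_m$. Evaluation on
$\Sigma_1,\ldots,\Sigma_r$ is an isomorphism $H^2(M;F)\to F^r$. If
$\beta:F\times F\to\rr$ is an invariant bilinear form, then for all
$\kappa\in H^2(M;F)$,
\[\langle\beta(\kappa\cup\kappa),[M]\rangle=
\sum_i\epsilon_i\,\beta\bigl(\kappa(\Sigma_i),\kappa(\Sigma_i)\bigr).\]
\end{lemma}

\begin{proof}
Poincar\'e duality and flatness give
$H^2(M;F)\cong H_2(M;F)\cong H_2(M_m)\otimes_{\zz E_m}F$. If
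$\kappa\cap[M]=\sum_i\Sigma_i\otimes f_i$, then
$\kappa(\Sigma_i)=\epsilon_if_i$. This proves the first claim, and
evaluating $\kappa$ on $\kappa\cap[M]$ proves the second.
\end{proof}

Choose cellular cycles in $M_1$ that represent the $\Sigma_i$. Let $D^m$
be the cellular chain complex of $M_m$ with $r$ extra free generators in
degree three, whose boundaries are the images of these cycles. This is
the algebraic blow-down. We have $D^m=\zz E_m\otimes_{\zz E_1}D^1$.
Also $H_1(D^m)=H_1(M_m)$, and $H_i(D^m)=0$ for $i\geq2$.

\begin{theorem}\label{thm:pd}
The group $E$ is a $4$-dimensional Poincar\'e duality group of
type~$FL$.
\end{theorem}

\begin{proof}
The complex $D^\infty$ is a finite resolution of $\zz$ by finitely
generated free $\zz E$-modules. For $i\neq2,3$ we have
$H^i(E;\zz E)\cong H^i(M;\zz E)\cong H_{4-i}(M_\infty)$, which is $\zz$
for $i=4$ and zero otherwise. There is also an exact sequence
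\[0\to H^2(E;\zz E)\to H^2(M;\zz E)\to(\zz E)^r\to H^3(E;\zz E)\to
H^3(M;\zz E).\]
The map to $(\zz E)^r$ is an isomorphism by Lemma~\ref{lem:eval}, and
the last term is $H_1(M_\infty)=0$.
\end{proof}

\section{A characteristic class}\label{sec:chern}

Throughout this section we fix an integer $d\geq2$ and an extension
\[1\to N\to\pi\to\Gamma\to1\]
such that $H_2(N;\qq)=0$ and $H_1(N;\qq)$ is a free $\qq\Gamma$-module.
Put $P=H_1(N;\rr)$. Its tensor powers, with the diagonal action, are
free $\rr\Gamma$-modules. Let $I$ be the augmentation ideal of $\rr N$,
so that $I/I^2=P$. The first lemma is well known.

\begin{lemma}\label{lem:gr}
Multiplication induces isomorphisms $P^{\otimes n}\to I^n/I^{n+1}$.
\end{lemma}

\begin{proof}
We have $\mathrm{Tor}_1^{\rr N}(\rr,I)=H_2(N;\rr)=0$. Since $\rr N/I^n$
has a finite filtration with trivial modules as factors, it follows that
$\mathrm{Tor}_1^{\rr N}(\rr N/I^n,I)=0$. Hence tensoring
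$0\to I^n/I^{n+1}\to\rr N/I^{n+1}\to\rr N/I^n\to0$ with $I$ preserves
exactness. This identifies $(I^n/I^{n+1})\otimes_\rr P$ with
$I^{n+1}/I^{n+2}$.
\end{proof}

Let $A=\rr\pi/I^{2d+1}\rr\pi$, and let $J$ be the kernel of
$A\to\rr\Gamma$, so that $J^{2d+1}=0$. The algebra $A$ is graded by
$\Gamma$. Its identity component is $\rr\oplus\nil$, where
$\nil=I/I^{2d+1}$. Let $U$ be the group of units generated by $1+\nil$
and the image of $\pi$, and put $U_n=1+\nil^n$. Then $U/U_1=\Gamma$. For
$1\leq n\leq2d$ we have $U_n/U_{n+1}=P^{\otimes n}$, on which $U$ acts
through $\Gamma$.

\begin{lemma}\label{lem:trace}
Let $\tau$ be a linear functional on $\nil^{2d}=P^{\otimes2d}$ that is
invariant under $\Gamma$ and under cyclic permutation of the factors.
Then $\tau$ extends to a trace on $A$, that is, a linear functional with
$\tau(ab)=\tau(ba)$.
\end{lemma}

\begin{proof}
Choose a basis for $P$ that is permuted freely by $\Gamma$. By
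Lemma~\ref{lem:gr}, lifting this basis identifies $\nil$ with the
truncated free algebra $\bigoplus_{n=1}^{2d}P^{\otimes n}$. Hence the
$n$th factor of the filtration of $\nil/[\nil,\nil]$ by the images of
the powers of $\nil$ is the space of cyclic words of length $n$.

Conjugation by $N$ is trivial on $\nil/[\nil,\nil]$, so this is a
filtered $\rr\Gamma$-module. Each factor is a permutation module with
finite stabilizers, and so is projective. The submodule of cyclic words
of length $2d$ is therefore a direct summand, and $\tau$ extends to a
$\pi$-invariant functional on $\nil$ that kills $[\nil,\nil]$.

Extend it by zero on $\rr$ and on the other homogeneous components
of~$A$. To check that this is a trace, it suffices to consider $a=a'g$
and $b=g^{-1}b'$, where $g\in\pi$ and $a',b'\in\rr\oplus\nil$. Then
$\tau(ba)=\tau(g^{-1}b'a'g)=\tau(a'b')=\tau(ab)$.
\end{proof}

Fix a trace $\tau$ on $A$. We recall the Chern--Weil construction for
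projective modules~\cite[Ch.~1]{karoubi}. Let $K$ be a compact connected
smooth manifold, possibly with boundary, and let $f:\pi_1(K)\to\Gamma$
be a homomorphism. All tensor products below are algebraic. The sections
of the flat bundle with fibre $\rr\Gamma$ form a finitely generated
projective module over $C^\infty(K)\otimes\rr\Gamma$. Since $J$ is
nilpotent, this module lifts to a finitely generated projective module
$\cale$ over $C^\infty(K)\otimes A$, which is unique up to isomorphism.
Choose an $A$-linear connection on $\cale$, with curvature $\Theta$. The
real 4-form $\tau(\tr(\Theta^2))$ is closed, and its cohomology class
does not depend on the connection.

This class is natural for smooth maps that are compatible with $f$.
Every finite complex is homotopy equivalent to a compact smooth manifold
with boundary, and so these classes define a homomorphism
\[\ch_\tau:H_4(\Gamma;\rr)\to\rr.\]

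\begin{proposition}\label{prop:formula}
Let $K$ be a finite connected complex, and suppose that
$f:\pi_1(K)\to\Gamma$ lifts to a homomorphism $\rho:\pi_1(K)\to U/U_d$.
Let $\kappa\in H^2(K;P^{\otimes d})$ be the obstruction to lifting
$\rho$ to $U/U_{d+1}$, and put $\beta(a,b)=\tau(ab)$. Then for all
$z\in H_4(K;\rr)$,
\[\ch_\tau(f_*z)=\langle\beta(\kappa\cup\kappa),z\rangle.\]
\end{proposition}

\begin{proof}
We may take $K$ to be a smooth manifold. By the uniqueness of lifts,
$\cale/\cale J^d$ is the module of sections of the flat bundle with
fibre $A/J^d$ defined by $\rho$. Since $\cale$ is projective, the flat
connection lifts to a connection on $\cale$.

Over a finite good cover of $K$, choose frames for $\cale$ that lift
flat frames. The transition functions have the form
$(1+\mu_{ij})h_{ij}$, where the $h_{ij}\in U$ are constant and the
functions $\mu_{ij}$ take values in $J^d$. The connection forms
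$\theta_i$ also take values in $J^d$. We now work modulo $J^{d+1}$, in
the \v{C}ech--de~Rham complex of the local system $J^d/J^{d+1}$, with
\v{C}ech differential $\delta$. The cocycle
$h_{ij}h_{jk}h_{ik}^{-1}-1$ represents $\kappa$. Up to signs, the
cocycle condition for the transition functions, the transformation rule
for $\theta$ and the formula for the curvature become
\[\delta\mu=\kappa,\qquad \delta\theta=\mathrm{d}\mu,\qquad
\Theta=\mathrm{d}\theta.\]
So $\Theta$ takes values in $J^d$, and its reduction modulo $J^{d+1}$ is
a de~Rham representative of $\pm\kappa$. Since $J^{2d+1}=0$, the form
$\tau(\Theta^2)$ depends only on this reduction, and it represents
$\beta(\kappa\cup\kappa)$.
\end{proof}

\begin{proposition}\label{prop:vanish}
For every trace $\tau$, the homomorphism $\ch_\tau$ is zero.
\end{proposition}

\begin{proof}
For $n\geq2$ put $N_n=N/\gamma_n^\qq N$ and
$\pi^{(n)}=\pi/\gamma_n^\qq N$. We claim that
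$H_4(\pi^{(n)};\qq)\to H_4(\Gamma;\qq)$ is onto.

The module $H_1(N_n;\qq)=H_1(N;\qq)$ is free. The five-term exact
sequence identifies $H_2(N_n;\qq)$ with
$(\gamma_n^\qq N/\gamma_{n+1}^\qq N)\otimes\qq$. By
Theorem~\ref{thm:nilp} this is the $n$th Lie power of $H_1(N;\qq)$. It
is a summand of the $n$th tensor power, and so is projective. Hence, in
the rational Lyndon--Hochschild--Serre spectral sequence for
$\pi^{(n)}\to\Gamma$, the terms in positions $(2,1)$ and $(1,2)$ vanish.
The only remaining differential on $H_4(\Gamma;\qq)$ takes values in a
quotient of $H_3(N_n;\qq)$. By naturality it factors through the
corresponding quotient of $H_3(N_{2n};\qq)$. But
$H_3(N_{2n};\qq)\to H_3(N_n;\qq)$ is zero, by both parts of
Theorem~\ref{thm:nilp}. This proves the claim.

The group $U_1$ is torsion-free and nilpotent of class at most $2d$, so
$\pi\to U$ factors through $\pi^{(2d+1)}$. By the claim, each class in
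$H_4(\Gamma;\rr)$ is carried by a finite complex $K$ for which $f$ lifts
all the way to $U$. For such a $K$ we have $\kappa=0$, and
Proposition~\ref{prop:formula} applies.
\end{proof}

\section{The obstruction}\label{sec:obstruction}

We first show that the blow-down cannot be realized by a space at any
finite stage.

\begin{theorem}\label{thm:obstruction}
Let $1\leq m<\infty$, and let $Y_m$ be a connected free
$E_m$-CW-complex with $H_2(Y_m;\qq)=0$. Then there is no
augmentation-preserving $E_m$-equivariant chain map
$C_*(M_m;\qq)\to C_*(Y_m;\qq)$, defined in degrees at most two, that
induces an isomorphism on $H_1$.
\end{theorem}

\begin{proof}
Suppose that $\psi$ is such a map. Put $\Gamma=E_m$,
$\pi=\pi_1(Y_m/E_m)$, $N=\pi_1(Y_m)$ and $d=2^m$. The group
$H_2(N;\qq)$ is a quotient of $H_2(Y_m;\qq)$, so it is zero. Using
$\psi$ we identify $H_1(N;\qq)$ with the free module on
$\xi_1,\ldots,\xi_r$. Thus Section~\ref{sec:chern} applies, and we use
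its notation. We shall find a trace for which $\ch_\tau$ is non-zero on
the image of $[M]$, contradicting Proposition~\ref{prop:vanish}.

\smallskip
\emph{The first lift.} The group $U/U_2$ is the extension of $\Gamma$
by $P$ obtained by pushing out $\pi$ along $N\to P$. If
$C=C_*(Y_m;\rr)$ and $v$ is the base vertex, then lifting loops to paths
identifies this extension with
\[\{(a,g)\in(C_1/\partial C_2)\rtimes\Gamma\,:\,\partial a=gv-v\}.\]
Let $v'$ be the base vertex of $M_m$, and choose $b\in C_1$ with
$\partial b=\psi(v')-v$. Send a loop in $M$ whose lift is the chain
$a'$, ending at $gv'$, to $(\psi(a')+b-gb,\,g)$. This defines a
homomorphism $\rho_1:G\to U/U_2$ over $\Gamma$, which sends
$\iota_i(x_m)$ to $1+\xi_i$.

\smallskip
\emph{Leading terms.} Substituting $y_k=1+X_k$ into $\omega$ gives
\[\omega=1+\sum_{k,l}c_{kl}X_kX_l+\hbox{terms of degree at least
three}.\]
The matrix $(c_{kl})$ is skew-symmetric, since $\omega$ lies in the
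commutator subgroup, and by inspection $c_{43}=-1$. Put $d_j=2^{m-j}$.
For each $i$ define $w_j^i\in P^{\otimes d_j}$ by downward induction
on~$j$:
\[w_m^i=\xi_i,\qquad w_j^i=\sum_{k,l}c_{kl}\,
\bigl(\iota_i(g_{jk})w^i_{j+1}\bigr)\otimes
\bigl(\iota_i(g_{jl})w^i_{j+1}\bigr).\]
Each $w_j^i$ is a Lie polynomial in the translates of $\xi_i$.

We claim that $w_j^1\neq0$. This element is a polynomial in the
$g\xi_1$ with $g\in\Gamma_m$. Give a monomial with first letter $g\xi_1$
the weight $\eta(g)$, and order $\zz^4$ lexicographically. If
$w^1_{j+1}\neq0$, then its four translates by the $g_{jk}$ have distinct
greatest weights, by property~2 of Theorem~\ref{thm:grope}. So they are
linearly independent, and $w^1_j\neq0$ because $c_{43}\neq0$.

\smallskip
\emph{Further lifts.} Suppose that $2\leq n\leq d$ and that
$\rho:G\to U/U_n$ lifts $\rho_1$. By property~1 of
Theorem~\ref{thm:grope} and downward induction, $\rho(\iota_i(x_j))$ is
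the image of an element of $1+w_j^i+\nil^{d_j+1}$, for $1\leq j\leq m$.
Hence the four elements $\rho(\iota_i(u_{0k}))$ have lifts
$\tilde u_k\in U$ such that
\begin{equation}\label{eq:lead}
\omega(\tilde u_1,\ldots,\tilde u_4)\in1+w_0^i+\nil^{d+1}.
\end{equation}
Let $\kappa_n\in H^2(G;P^{\otimes n})$ be the obstruction to lifting
$\rho$ to $U/U_{n+1}$. We regard it as a class on $M$, using the
injection $H^2(G;P^{\otimes n})\to H^2(M;P^{\otimes n})$. Over the
kernel of $G\to\Gamma$ the extension that $\kappa_n$ classifies is
central, and $\Sigma_i$ is the class of the relator $\omega$. So, up to
a sign convention, $\kappa_n(\Sigma_i)$ is
$\omega(\tilde u_1,\ldots,\tilde u_4)-1$ modulo $\nil^{n+1}$.

If $n<d$ this is zero for all $i$, by~(\ref{eq:lead}). Then $\kappa_n=0$
by Lemma~\ref{lem:eval}, and $\rho$ lifts. We thus arrive at a
homomorphism $G\to U/U_d$ whose obstruction satisfies
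$\kappa_d(\Sigma_i)=\pm w_0^i$. By Proposition~\ref{prop:formula} and
Lemma~\ref{lem:eval}, for every trace $\tau$ on $A$,
\begin{equation}\label{eq:ch}
\ch_\tau([M])=\sum_i\epsilon_i\,\tau(w_0^i\otimes w_0^i).
\end{equation}

\smallskip
\emph{A trace.} The elements $g\xi_i$, for $g\in\Gamma$, form a basis
for $P$. Let $\mathcal B$ be the finite set of those that occur in
$w_0^1$. Take a Euclidean space with an orthonormal basis consisting of
the words in $\mathcal B$ of length at most $d$. For $b\in\mathcal B$,
let $L_b$ be left multiplication by $b$, taken to be zero on words of
length $d$. Define a representation $\varphi$ of the tensor algebra of
$P$ by setting $\varphi(b)=L_b-L_b^{\mathsf T}$ for $b\in\mathcal B$, and
sending all other basis elements to zero. Then $\varphi$ takes Lie
polynomials to skew-symmetric matrices. Also $\varphi(w_0^1)\neq0$,
because its value on the empty word has $w_0^1$ as its component of
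length $d$.

For $a\in P^{\otimes2d}$ put
\[\tau(a)=\sum_{g\in\Gamma}\tr\,\varphi(ga).\]
The sum is finite because $\Gamma$ permutes the basis freely. This
functional is invariant under $\Gamma$ and under cyclic permutations, so
by Lemma~\ref{lem:trace} it extends to a trace on $A$. For $i\neq1$ we
have $\varphi(gw_0^i)=0$ for all $g$. The square of a non-zero real
skew-symmetric matrix has negative trace, and so
\[\tau(w_0^1\otimes w_0^1)=
\sum_{g\in\Gamma}\tr\bigl(\varphi(gw_0^1)^2\bigr)<0.\]
Hence~(\ref{eq:ch}) is non-zero, which is the required contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $k=n-4$. By Theorem~\ref{thm:pd}, $E\times\zz^k$ is an
$n$-dimensional Poincar\'e duality group of type $FL$. It contains $B$.
A countable group has only countably many finitely generated subgroups,
so varying $B$ gives continuously many isomorphism types.

Suppose that $E\times\zz^k$ is of type $FH_3(\qq)$. Then there is a
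finite connected complex $X$ with a regular $(E\times\zz^k)$-cover
$Y_\infty$ whose reduced rational homology vanishes in degrees at most
two. The group $\pi_1(X)$ is finitely presented, so its map to
$E\times\zz^k$ lifts to $E_{m_0}\times\zz^k$ for some finite $m_0$.
Since $E_{m_0}$ is finitely generated, the resulting map to
$E_m\times\zz^k$ is onto for all large $m$. Let $Y_m$ be the
corresponding cover of $X$.

Put $R_m=\qq[E_m\times\zz^k]$, and consider the complexes of finitely
generated free $R_m$-modules
\[C_*(Y_m;\qq)\qquad\hbox{and}\qquad D^m\otimes C_*(\rr^k;\qq).\]
Both are compatible with change of rings as $m$ increases. For
$m=\infty$, both augmented complexes are exact in degrees at most two.
So there are augmentation-preserving chain maps between them in both
directions, defined in degrees at most three, together with homotopies
from the two composites to the identity, defined in degrees at most two.
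These data amount to finitely many matrices over $R_\infty$ that satisfy
finitely many equations. Since $R_\infty=\varinjlim R_m$, such data
exist over $R_m$ for all large finite $m$.

Fix such an $m$. We obtain a chain map
$D^m\otimes C_*(\rr^k;\qq)\to C_*(Y_m;\qq)$, in degrees at most three,
that induces isomorphisms on $H_1$ and $H_2$. In particular
$H_2(Y_m;\qq)=0$. A vertex of $\rr^k$ gives an $E_m$-equivariant
inclusion $C_*(M_m;\qq)\to D^m\otimes C_*(\rr^k;\qq)$, which is an
isomorphism on $H_1$. The composite of these two maps contradicts
Theorem~\ref{thm:obstruction}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Suppose that one of the groups is such a quotient. Take a finite
presentation complex for the finitely presented group, and let $Y$ be
its cover with fundamental group $N$. Then $H_1(Y;\qq)=0$. Since the
quotient is of type $FL$, the module $H_2(Y;\qq)$ is finitely generated.
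Since $H_2(N;\qq)=0$, it is generated by spherical classes. Attaching
finitely many free orbits of 3-cells to $Y$ would show that the quotient
is of type $FH_3(\qq)$.
\end{proof}

\section{Closing remarks}\label{sec:ques}

The theorem of Igusa and Orr is needed only to reach the sharp condition
$FH_3(\qq)$. If $Y_\infty$ is acyclic, then for large $m$ the image of
$[M]$ in $H_4(E_m;\rr)$ comes from $H_4(Y_m/E_m;\rr)$. In that case
$\ch_\tau([M])=0$ follows directly from Proposition~\ref{prop:formula}.

Poincar\'e duality groups of dimension at most two are fundamental
groups of closed aspherical manifolds~\cite{el}. So the question of
Kapovich and Kleiner now remains only in dimension three, where our
construction does not apply.

Our groups are not finitely presented, since a finitely presented group
of type $FL$ has a finite classifying space. For a finitely presented
Poincar\'e duality group, type $FH$ is equivalent to type $FL$, and our
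obstruction says nothing about whether this always holds.

The Chern character confines the argument to characteristic zero. We do
not know whether the group $E$ is of type $FH_3(\mathbb F_p)$ for any
prime $p$. Nor do we know whether there is a Poincar\'e duality group
that is of type $FH_3(\zz)$ but not of type $FH$.

\end{document}
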